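\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\SO}{SO}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Superintegrable surfaces via complex geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article applies twistor methods to natural Hamiltonian systems on closed surfaces with three independent integrals polynomial in the momenta. The potential of such a system is constant, and the surface is a Zoll sphere or a round projective plane. Those with a Killing field are classified, in all degrees, by finite sets of points in a slit plane with rational weights.

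Shearing twistor space along the orbits of several holomorphic actions gives examples with no Killing field, indeed with no integral below any prescribed degree. They are dense among the Zoll metrics near the round one. This settles a problem of Bolsinov, Matveev, Miranda and Tabachnikov \cite{BMMT}: the systems they ask for do not exist with a non-constant potential, and exist in abundance without one.
\end{abstract}

\maketitle

\section{Introduction and overview}

Let $M$ be a closed connected surface with a smooth Riemannian metric $g$ and a smooth potential $U$. The Hamiltonian $H=\frac12|p|^2+U$ is \emph{superintegrable} if it has two integrals $F_1,F_2$, polynomial in the momenta $p$, such that $\dd H,\dd F_1,\dd F_2$ are linearly independent somewhere. When $U=0$ the same word is applied to the metric. The basic example is the round sphere.

Bolsinov, Matveev, Miranda and Tabachnikov \cite[\S2.2]{BMMT} pose the problem of constructing a superintegrable system on $S^2$, with non-constant potential, which has no non-trivial integral of degree one or two. As far as we know, no such system was known even with zero potential: every previous example on $S^2$ has a Killing field. Our results are as follows.
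\begin{itemize}
\item The potential of a superintegrable system is constant, and $(M,g)$ is a Zoll sphere or a round projective plane (Theorem \ref{no potential}). So the problem, taken literally, has no solution.
\item The superintegrable metrics on $S^2$ with a Killing field are given by one explicit formula. It depends on finitely many points of $\C\setminus[1,\infty)$ with rational weights, from which the least degree of the extra integral can be read off (Theorem \ref{classification}).
\item For every $n$, each Zoll metric close to the round one is a $C^\infty$ limit of superintegrable metrics with no non-trivial integral of degree at most $n$ (Theorem \ref{density}). So for geodesic flows the problem has a great many solutions. A simple one, with integrals of degrees three and five, is written down in Section \ref{formulae}.
\end{itemize}

The method comes from Donaldson and Fine's work on toric anti-self-dual 4-manifolds \cite{DF}. They observe that the orbits of a holomorphic action on twistor space touch a twistor line at isolated points, near which they cut it in pairs. This gives an involution $\tau$ and a $\tau$-odd function $\phi$, which records the group element joining the two points of a pair. These data determine the geometry. Conversely, $\phi$ can be prescribed by gluing with a translation along the orbits, and the metric is then found from a Riemann--Hilbert problem.

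We apply both halves of this idea to LeBrun and Mason's twistor space of a Zoll surface \cite{LM1,LM2}. The first half gives the classification: superintegrability forces a power of $e^{i\phi}$ to be a rational function. For the second half the new point is that the action need not come from a symmetry of the metric. The twistor space is always the same affine quadric, which carries many unipotent actions, and so translations along the orbits of different actions can be composed. The approximation technique of Anders\'en--Lempert and Forstneri\v c--Rosay \cite{AL,FR} then gives density. (For its use on such quadrics see \cite{KK}.)

The closest earlier work concerns surfaces of revolution. Matveev and Shevchishin \cite{MS} described the metrics with a linear and a cubic integral and found examples on $S^2$. These were made explicit by Valent, Duval and Shevchishin \cite{VDS}, and the cubic case has recently been revisited by Dullin, Matveev, Palshin and Scapucci \cite{DMPS}. Valent \cite{Va} found Zoll families with integrals of higher degree, and our formula with real points and weights $\pm1$ is his. Without symmetry, Kiyohara \cite{Ki} constructed Zoll metrics with one polynomial integral of arbitrary degree, but Matveev \cite{Ma} has shown that they are not superintegrable.

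Two things are not done here. We give no explicit list of all the superintegrable metrics without symmetry. We also do not know whether \emph{every} Zoll metric is a limit of superintegrable ones; the proof covers those which can be deformed to the round metric through Zoll metrics of non-negative curvature.

\section{Review of Zoll surfaces and their twistor spaces}

A \emph{Zoll metric} is a metric on $S^2$ whose geodesics are all simple closed curves of the same length $L$. Three classical facts will be needed.
\begin{enumerate}
\item[(Z1)] If all geodesics of a closed surface are closed, then its fundamental group is finite \cite[Chapter 7]{Be} and the metric on its universal cover is Zoll \cite{GG}. If the surface is $\R\mathbb P^2$, it is round \cite{Pr}.
\item[(Z2)] A Zoll metric has area $L^2/\pi$ \cite{We}. Equivalently, its space of oriented geodesics has symplectic area $2L$.
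\item[(Z3)] The Zoll metrics with $L=2\pi$ and a non-zero Killing field are
\begin{equation}\label{revolution}
g=(1+h(\cos r))^2\dd r^2+\sin^2r\,\dd\theta^2,
\end{equation}
where $h\colon[-1,1]\to(-1,1)$ is smooth and odd, with $h(1)=0$ \cite[Corollary 4.16]{Be}.
\end{enumerate}
Except in Section \ref{closed orbits}, Zoll metrics are scaled so that $L=2\pi$. Convergence of metrics and of submanifolds is meant in $C^\infty$.

A polynomial integral of a geodesic flow restricts on the unit tangent bundle $SM$ to a flow-invariant function with finitely many Fourier modes in the fibre angle. Conversely, the even and odd parts of such a function are invariant and extend to homogeneous polynomials. Polynomial integrals will therefore be regarded as functions on $SM$. The degree is the largest absolute value of a mode, and the trivial integrals are the constants. A metric is superintegrable when it has two real polynomial integrals with $\dd F_1\wedge\dd F_2\not\equiv0$ on $SM$.

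Now let $M$ be oriented and let $D\subset TM$ be the closed unit disc bundle. Locally $g=e\bar e$ for a $(1,0)$-form $e$, with $\dd e=-i\omega\wedge e$ and $\dd\omega=-K\,\dd A$, where $K$ is the curvature. The function $\zeta=e(v)$ is a fibre coordinate on $D$. The Liouville form of $SM$ extends, away from the zero section, as $\lambda=\frac12(\zeta^{-1}e+\zeta\bar e)$. Then
\[
\dd\lambda=-\tfrac12\kappa\wedge\mu,\qquad
\kappa=\frac{\dd\zeta}{\zeta}+i\omega,\qquad
\mu=\zeta^{-1}e-\zeta\bar e.
\]
The forms $\zeta\kappa,\zeta\mu$ span the $(1,0)$-forms of a complex structure on the interior of $D$.

On the complex side, consider the affine quadric and its holomorphic area form
\[
Q=\{w\in\C^3:w\cdot w=1\},\qquad \Omega_w(\xi,\eta)=\det(w,\xi,\eta).
\]
Write $\overline Q$ for the projective closure. Call an embedded 2-sphere $N\subset Q$ \emph{admissible} if $N=-N$ and $\Omega|_N$ is real and nowhere zero. Such a sphere is totally real, and Lagrangian for the symplectic form $\im\Omega$. The real sphere $S=Q\cap\R^3$ is an example.

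\begin{theorem}[LeBrun--Mason \cite{LM1,LM2}]\label{LM}
For each Zoll metric there is a smooth map $\beta\colon D\to\overline Q$, with $\beta(-v)=-\beta(v)$, which has the following properties.
\begin{enumerate}
\item On $SM$ it induces an embedding of the space of oriented geodesics. The image $N$ is admissible and $\beta^*\Omega=\dd\lambda$.
\item It maps the interior of $D$ biholomorphically onto $\overline Q\setminus N$, and the zero section onto the conic at infinity.
\item It embeds each closed fibre of $D$.
\end{enumerate}
\end{theorem}

LeBrun and Mason use unoriented geodesics and the plane $\overline Q/\{\pm1\}=\C\mathbb P^2$; the statement above is the lift of theirs to the branched double cover. The normalisation of $\beta^*\Omega$ comes from (Z2), since $N$ generates $H_2(Q)$ and $S$ has area $4\pi$. We call $\beta$ a \emph{twistor map} and $N$ the \emph{sphere of $g$}. The sphere of the round metric is $S$.

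The next lemma is an instance of the relation between integrals and holomorphic functions studied in \cite{BLP}.

\begin{lemma}\label{polynomials}
Let $n\geq0$. Pull-back by $\beta$ identifies the polynomial functions of degree at most $n$ on $Q$ with the smooth flow-invariant functions on $SM$ which have no Fourier modes below $-n$. In particular, the real polynomial integrals of degree at most $n$ are the polynomials of degree at most $n$ which are real on $N$.
\end{lemma}

\begin{proof}
A polynomial of degree $n$ has a pole of order at most $n$ at the centre of each disc, so its boundary value has no modes below $-n$.

Conversely, an invariant function $F$ with no such modes extends meromorphically over each disc. Invariance says that $\dd F\wedge\dd\lambda=0$ on $SM$. The only coefficient of this 3-form is meromorphic in $\zeta$, so it vanishes in the interior too, and there the equation says that $F$ is holomorphic. Thus $F$ is continuous on $Q$ and holomorphic off $N$. As $N$ has real codimension two, $F$ is holomorphic on $Q$. It has a pole of order at most $n$ at infinity and so is a polynomial of degree at most $n$. Finally, a real function with no modes below $-n$ has none above $n$.
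\end{proof}

The case $n=1$ shows that $\beta$ and $N$ are unique up to the action of $\SO(3,\C)$.

\section{Closed orbits}\label{closed orbits}

This section reduces the study of superintegrable systems to that of Zoll metrics. No analyticity is assumed.

\subsection{Geodesic flows}

\begin{proposition}\label{all closed}
All geodesics of a superintegrable metric on a closed surface are closed.
\end{proposition}

\begin{proof}
Both $\dd F_1\wedge\dd F_2$ and $\dd\lambda$ have the geodesic spray in their kernel, so $\dd F_1\wedge\dd F_2=F_3\,\dd\lambda$ on $SM$. The function $F_3$ is again a polynomial integral, and it is not identically zero. Let $W$ be the open invariant set where $F_3\neq0$.

Suppose that an orbit in $W$ closes after time $T$. Since $F_1,F_2$ are coordinates on a small transversal, the return map is the identity and the nearby orbits are closed too. Their lengths equal $T$, by the first variation formula. The points of $W$ fixed by the time $T$ flow therefore form an open and closed subset of $W$. By Sard's theorem, each component of $W$ meets a regular fibre of $(F_1,F_2)\colon SM\to\R^2$, and such a fibre is a union of closed orbits. Hence the closure of each component of $W$ consists of periodic points.

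Call $x\in M$ exceptional if $F_3$ vanishes on the whole fibre $S_xM$. Over any other point $F_3$ has finitely many zeros, so every unit vector there lies in the closure of a component of $W$. It thus suffices to show that there are finitely many exceptional points.

Suppose they accumulate at $x$, and choose more than $2\deg F_3$ of them in a convex ball about $x$. If $y$ lies in the ball, and on none of the chords through two chosen points, then the directions from $y$ to these points are distinct. They are zeros of $F_3$, so $y$ is exceptional. By continuity the whole ball is exceptional. The set of accumulation points is therefore open as well as closed. It is not all of $M$, so it is empty.
\end{proof}

\subsection{Potentials}

\begin{theorem}\label{no potential}
If $H=\frac12|p|^2+U$ is superintegrable on a closed surface $M$, then $U$ is constant and $(M,g)$ is a Zoll sphere or a round projective plane.
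\end{theorem}

\begin{proof}
Where $\dd H\neq0$, the independence of $H,F_1,F_2$ is equivalent to $\{F_1,F_2\}\neq0$. So this bracket is a non-zero polynomial on some cotangent plane, and it vanishes identically on only finitely many of the levels $H=E>\max U$. Such a level is the unit cotangent bundle of the Jacobi metric $g_E=2(E-U)g$, and its trajectories are reparametrised geodesics of $g_E$. Hence $g_E$ is superintegrable for all but finitely many $E>\max U$. Only these energies are considered below.

By Proposition \ref{all closed} and (Z1), after passing to the universal cover each $g_E$ is Zoll. By (Z2) its geodesics have length $L(E)$, where
\[
L(E)^2=2\pi\int_M(E-U)\,\dd A.
\]
Let $\gamma_E$ be the trajectory of energy $E$ which leaves a maximum point of $U$ in a fixed direction, and let $T(E)$ be its period. The first variation formula gives
\[
L'(E)=\int_{\gamma_E}\frac{\dd s}{\sqrt{2(E-U)}}=T(E),
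\]
where $s$ is arc length for $g$. So $T(E)=\pi\operatorname{Area}(g)/L(E)$.

Suppose that $U$ is not constant and let $E$ decrease to $\max U$. Then $L(E)$ has a positive limit and $T(E)$ stays bounded. On bounded time intervals, however, $\gamma_E$ converges uniformly to the equilibrium at the maximum. Hence
\[
L(E)=\int_0^{T(E)}2\bigl(E-U(\gamma_E(t))\bigr)\,\dd t\to0,
\]
a contradiction. So $U$ is constant, and the rest follows from (Z1).
\end{proof}

\section{Twistor spaces with a $\C^*$-action}

Assume in this section that $g$ is the Zoll metric (\ref{revolution}). The Killing field induces a $\C^*$-action on twistor space. Following \cite{DF}, the plan is to read off the whole metric from the way in which the orbits meet a single twistor disc. Everything needed can be computed on the boundary of that disc.

\subsection{Extracting the odd function}

Write $x=\cos r$ and $\rho=\sin r$. Let $\alpha$ be the angle from $\partial_\theta$ towards $\partial_r$, and put
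\[
\zeta=e^{i\alpha},\qquad z=\rho\cos\alpha,\qquad y=\rho\sin\alpha.
\]
Thus $z$ is the Clairaut integral. The geodesic equations are
\[
\dot r=\frac{\sin\alpha}{1+h},\qquad
\dot\theta=\frac{\cos\alpha}{\rho},\qquad
\dot\alpha=\frac{x\cos\alpha}{\rho(1+h)}.
\]
Since $h$ is odd and vanishes at $1$, there is a smooth function $k$ on $[0,1]$ with $h(x)=x\rho^2k(\rho^2)$. Define
\begin{equation}\label{phi}
\phi=z\int_0^yk(z^2+t^2)\,\dd t,\qquad
\Lambda_s(\zeta)=s\cos\alpha-i\sin\alpha.
\end{equation}
The geodesic equations give $\dot y=x/(1+h)$, and hence $\dot\phi=h\dot\theta/(1+h)$. They also give $\dot\Lambda_x=-i\dot\theta\Lambda_x/(1+h)$. It follows that
\[
u=e^{i\theta}\Lambda_x(\zeta)e^{-i\phi}
\]
is an integral, with $|u|^2=1-z^2$. It is continuous over the poles, where $\phi$ vanishes, and so by invariance it is smooth on all of $SM$.

The orbits of the action lie in the level sets of $z$. They meet each fibre circle in pairs of points exchanged by $\tau(\zeta)=\zeta^{-1}$, and touch it at $\zeta=\pm1$. Concretely, a geodesic which leaves a parallel at angle $\alpha$ returns to it at angle $-\alpha$, so the geodesics $\zeta$ and $\tau(\zeta)$ differ by a rotation. Over the equator this rotation is $u(\tau\zeta)/u(\zeta)=-e^{2i\phi}$. So $\tau$ and the $\tau$-odd function $\phi$ are, up to normalisation, the data of \cite{DF}.

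The restriction of $\phi$ to a fibre over the equator determines the metric. Indeed, for $0<\alpha<\pi$ it equals
\begin{equation}\label{abel}
\frac z2\int_{z^2}^1\frac{k(t)\,\dd t}{\sqrt{t-z^2}},
\end{equation}
and the Abel transform is injective.

Now suppose that $g$ is superintegrable. Integrals invariant under rotation are locally functions of $z$, so some polynomial integral is not invariant. Taking a Fourier component in $\theta$ gives a non-zero polynomial integral $F$ proportional to $e^{im\theta}$, with $m\geq1$. The ratio $F/u^m$ is invariant under both the flow and the rotations. So on each fibre where $F\not\equiv0$,
\begin{equation}\label{ratio}
\frac{F(\zeta)}{F(\zeta^{-1})}
=\left(\frac{\Lambda_x(\zeta)}{\Lambda_x(\zeta^{-1})}\right)^me^{-2im\phi}.
\end{equation}
This applies over the equator, since every geodesic meets it. There $R=e^{2im\phi}$ is consequently a \emph{rational} function of $\zeta$.

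The function $R$ is even, has winding number zero round the circle, and satisfies $R(\zeta^{-1})=R(\zeta)^{-1}$ and $R(1)=1$. Therefore
\begin{equation}\label{R}
R=\prod_j\left(\frac{1-b_j\zeta^{-2}}{1-b_j\zeta^2}\right)^{n_j}
\end{equation}
for distinct points $b_j$ with $0<|b_j|<1$ and non-zero integers $n_j$. Since $|R|=1$ on the circle, the set of pairs $(b_j,n_j)$ is invariant under conjugation.

\subsection{Recovering the metric}

It remains to find the function $k$ corresponding to one factor of (\ref{R}). For $a\in\C\setminus[1,\infty)$ put
\[
k_a(t)=\frac{(1-at)^{-1/2}-1}{t},\qquad s=(1-a\rho^2)^{1/2},
\]
where square roots have positive real part. Let $\phi_a$ be defined from $k_a$ by (\ref{phi}). For real $a$ and $z>0$, differentiation in $y$ shows that $\phi_a=\arctan(y/sz)-\arctan(y/z)$. Since $\Lambda_s(\zeta)\Lambda_s(\zeta^{-1})=1-az^2$, this says that
\begin{equation}\label{factor}
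e^{-i\phi_a}=\frac{\zeta\,\Lambda_s(\zeta)}{(1-az^2)^{1/2}},\qquad
e^{i\phi_a}=\frac{\zeta^{-1}\Lambda_s(\zeta^{-1})}{(1-az^2)^{1/2}}.
\end{equation}
By analytic continuation these formulae hold for all $a$ and $\alpha$. They give
\[
e^{2i\phi_a}=\frac{1-b\zeta^{-2}}{1-b\zeta^2},\qquad b=\frac{1-s}{1+s}.
\]
Over the equator, $a=4b/(1+b)^2$, and this is a bijection from the unit disc to $\C\setminus[1,\infty)$. Let $a_j$ correspond to $b_j$ and put $q_j=n_j/m$. Then (\ref{R}) says that $\phi=\sum q_j\phi_{a_j}$ over the equator. By (\ref{abel}), $k=\sum q_jk_{a_j}$.

Conversely, suppose that $k$ has this form with each $q_j$ rational, and choose $m\geq1$ so that the $n_j=mq_j$ are integers. By (\ref{factor}), the integral $F=u^m\prod(1-a_jz^2)^{|n_j|/2}$ equals
\begin{equation}\label{integral}
e^{im\theta}\Lambda_x(\zeta)^m
\prod_{n_j>0}\bigl(\zeta\Lambda_{s_j}(\zeta)\bigr)^{n_j}
\prod_{n_j<0}\bigl(\zeta^{-1}\Lambda_{s_j}(\zeta^{-1})\bigr)^{-n_j}.
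\end{equation}
Write $n_\pm=\sum_j\max(\pm n_j,0)$. Then (\ref{integral}) is a Laurent polynomial in $\zeta$ with modes from $-m-2n_-$ to $m+2n_+$. So $\re F$ is a polynomial integral, independent of $z$, and $g$ is superintegrable.

No non-zero polynomial integral proportional to $e^{im\theta}$ has smaller degree. To see this, take a fibre with $0<x<1$ on which such an integral is non-zero, with modes running from $-A$ to $B$. The numbers $x,s_j$ are distinct, differ from $1$ and have positive real part. So the right side of (\ref{ratio}) has $2(m+n_++n_-)$ zeros in $\C^*$, and it has order $2(n_+-n_-)$ at the origin. Hence
\[
A+B\geq2(m+n_++n_-),\qquad B-A=2(n_+-n_-).
\]
Thus $B\geq m+2n_+$ and $A\geq m+2n_-$.

\subsection{The classification}

The pairs $(a_j,q_j)$ are determined by $\phi$, and a metric determines $h$ up to the change of sign coming from $r\mapsto\pi-r$. The preceding discussion therefore gives the following result.

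\begin{theorem}\label{classification}
Up to scale and isometry, the superintegrable metrics on $S^2$ with a non-zero Killing field are exactly the metrics \textup{(\ref{revolution})} with
\[
h(x)=x\sum_jq_j\left(\frac1{\sqrt{1-a_j(1-x^2)}}-1\right).
\]
Here the $a_j$ are finitely many distinct non-zero points of $\C\setminus[1,\infty)$ and the $q_j$ are non-zero rationals. The set of pairs $(a_j,q_j)$ is invariant under conjugation, and $|h|<1$ on $[-1,1]$. The metric determines this set up to a simultaneous change of sign of the $q_j$.

If $m$ is the least common denominator of the $q_j$ and $q_\pm=\sum_j\max(\pm q_j,0)$, then the least degree of a polynomial integral which is not invariant under rotation is
\[
m\bigl(1+2\max(q_+,q_-)\bigr).
\]
\end{theorem}

For example, degree two never occurs. Degree three means one real point of weight $\pm1$, or two real points of weights $1$ and $-1$. A single small real point of weight $1/m$ gives degree $m+2$, so every degree from three onwards occurs.

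\section{Shearing along several actions}

To dispense with the Killing field, we work with the sphere $N$ in place of the metric. By Lemma \ref{polynomials}, the aim is to find admissible spheres on which many polynomials are real.

\subsection{From spheres to metrics}

The following is a version of the converse construction of \cite{LM1}. The proof is included because it is needed near an arbitrary Zoll metric, and because it gives a formula.

\begin{proposition}\label{deform}
Let $N$ be the sphere of a Zoll metric $g$. Every admissible sphere $N'$ sufficiently close to $N$ is the sphere of a Zoll metric $g'$, which can be chosen so that $g'\to g$ as $N'\to N$.
\end{proposition}

\begin{proof}
Consider odd holomorphic maps $w$ from the punctured unit disc to $Q$, with a simple pole at $0$, which are of class $C^{j,1/2}$ up to the boundary. They form a Banach manifold. The Riemann--Hilbert problem is to find those with boundary on $N'$. For $N'=N$ there is a compact family of solutions $\zeta\mapsto\beta(\zeta v)$, parametrised by $v\in SM$. It is an embedded copy of $SM$, as one sees by taking residues.

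To linearise at one of these, put $t=i\zeta\,\dd w/\dd\zeta$. This is nowhere zero, and is tangent to $N$ along the boundary. A variation $\delta w$ is odd, has at most a simple pole, and satisfies $w\cdot\delta w=0$. Put
\[
b=\Omega(t,\delta w)=(w\times t)\cdot\delta w.
\]
If $w=p_0\zeta^{-1}+p_1\zeta+\cdots$, then $p_0\cdot p_0=0$ and $2p_0\cdot p_1=1$. So $w\times t$ is holomorphic at $0$, with non-null value $2i\,p_0\times p_1$. Hence $\zeta w$ and $w\times t$ are independent at every point of the closed disc. It follows that $b$ can be any odd function which is holomorphic except for at most a simple pole at $0$. Moreover $b=0$ exactly when $\delta w=at$ with $a$ even and holomorphic.

Along the boundary choose an odd vector field $t'$ tangent to $N$ with $\Omega(t,t')=1$. Then $\delta w=at+bt'$ there, and $\delta w$ is tangent to $N$ when $a$ and $b$ are real. The linearised problem thus splits into two scalar ones, solved in turn. The first prescribes the odd function $\im b$. It is always soluble, with kernel
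\begin{equation}\label{kernel}
b=c\zeta^{-1}+\bar c\zeta,\qquad c\in\C.
\end{equation}
The second prescribes the even function $\im a$. It is always soluble, with kernel the real constants. So the linearisation is surjective with three-dimensional kernel.

By the implicit function theorem, the solutions for $N'$ near the given family form a compact 3-manifold $P$. They are smooth up to the boundary and, since $j$ is arbitrary, $P$ converges smoothly to $SM$ as $N'\to N$. Rotation of $\zeta$ gives a free circle action on $P$, with generator $V$ say. The position of the pole identifies $P/S^1$ with the conic at infinity, and so with $M$. Evaluation at $\zeta=1$ is a circle fibration $\beta'\colon P\to N'$.

Define real forms on $P$ by
\[
\sigma=\beta'^*\Omega,\qquad \nu=\iota_V\sigma,\qquad \lambda'=-\mathcal L_V\nu.
\]
The pull-back of $\nu$ under rotation by $\alpha$ takes the value $b(e^{i\alpha})$ on $\delta w$. As $\Omega$ is real on $N'$, this function $b$ still has the form (\ref{kernel}). So $\mathcal L_V^2\nu=-\nu$. The closed form $\sigma-\dd\lambda'=\sigma+\mathcal L_V^2\sigma$ is therefore annihilated by $\iota_V$, and so is invariant. But it changes sign under rotation by $\pi$, since $w\mapsto-w$ reverses $\Omega$. Hence $\sigma=\dd\lambda'$.

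The forms $\lambda'$ and $\nu$ annihilate $V$ and are rotated into each other by the circle action. They are pointwise independent, because this is so when $N'=N$. Thus
\begin{equation}\label{metric}
g'=\lambda'^2+\nu^2
\end{equation}
descends to a metric on $M$, with unit circle bundle $P$ and Liouville form $\lambda'$. It tends to $g$ as $N'\to N$. Since $\dd\lambda'=\beta'^*\Omega$, its geodesics are the fibres of $\beta'$. By (Z1) and (Z2) it is Zoll, of length $2\pi$.

Finally, the components of $\beta'$ are odd integrals with no modes below $-1$. By Lemma \ref{polynomials}, $\beta'$ is a twistor map of $g'$ followed by a linear map of $\C^3$. This linear map preserves $Q$ and $\Omega$, so $N'$ is the sphere of $g'$.
\end{proof}

\subsection{Producing the integrals}

Each non-zero $\ell\in\C^3$ with $\ell\cdot\ell=0$ gives a unipotent $\C$-action on $Q$. It is generated by the vector field $\ell\times w$, whose Hamiltonian with respect to $\Omega$ is $\ell\cdot w$. Given an odd polynomial $\phi$ in one variable, translate each orbit along itself by $\phi'(\ell\cdot w)$. This defines the \emph{shear}
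\begin{equation}\label{shear}
w\mapsto w+\phi'(\ell\cdot w)\,\ell\times w+\tfrac12\phi'(\ell\cdot w)^2(\ell\cdot w)\,\ell.
\end{equation}
It is the time one flow of the Hamiltonian $\phi(\ell\cdot w)$, and its inverse is the shear defined by $-\phi$.

Let $\Gamma$ be the group generated by all shears. Its elements are odd polynomial automorphisms of $Q$ which preserve $\Omega$, so they take admissible spheres to admissible spheres. The linear shears generate $\SO(3,\C)$.

\begin{proposition}\label{superintegrable}
If the sphere of a Zoll metric is $\Phi(S)$ for some $\Phi\in\Gamma$, then the metric is superintegrable.
\end{proposition}

\begin{proof}
The three components of $\Phi^{-1}$ are polynomials which are real on $\Phi(S)$. By Lemma \ref{polynomials}, the components of $J=\Phi^{-1}\circ\beta$ are polynomial integrals. The map $J\colon SM\to S$ has rank two everywhere.
\end{proof}

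\subsection{Moving a sphere by shears}

The map $w\mapsto-w$ reverses the symplectic form $\im\Omega$. So, by the equivariant form of Weinstein's neighbourhood theorem, the admissible spheres near a given one $N$ are the graphs of $\dd f$ in $T^*N$, for small odd functions $f$ on $N$.

We also use a theorem of Forstneri\v c \cite{Fo}: a compact, totally real, polynomially convex submanifold of $\C^n$ remains polynomially convex under $C^2$-small perturbations. The last step in the proof below is the standard argument of \cite{AL,FR}.

\begin{lemma}\label{move}
A polynomially convex admissible sphere $N$ has a neighbourhood $\mathcal U$, in the space of admissible spheres, with the following property. If $N_0\in\mathcal U$ is real analytic, then $\mathcal U$ lies in the closure of the orbit $\Gamma\cdot N_0$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ consist of the graphs of $\dd f$ for $f$ in a $C^3$-ball, so small that they are all polynomially convex. Any $N'\in\mathcal U$ is joined to $N_0$ by a straight line in this ball. That path is the flow of $N_0$ under an odd real Hamiltonian, with respect to $\im\Omega$. Approximate the Hamiltonian, on a compact neighbourhood of the path, by an odd real polynomial $\chi$ in $\re w$ and $\im w$. The flow of $\chi$ gives a real analytic family $N_t\in\mathcal U$, $0\leq t\leq1$, with $N_1$ as close as we please to $N'$. It suffices to approximate $N_1$ by spheres in $\Gamma\cdot N_0$.

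Since $N_t$ is real analytic and totally real, $\chi|_{N_t}$ extends to an odd holomorphic function $\chi_t$ near $N_t$, depending analytically on $t$. Let $\xi_t$ be the Hamiltonian field of $i\chi_t$ with respect to $\Omega$. This is also the Hamiltonian field of $\re\chi_t$ with respect to $\im\Omega$. The function $\re\chi_t-\chi$ vanishes on the Lagrangian $N_t$, so its Hamiltonian field is tangent to $N_t$. Hence the flow $\Psi_t$ of $\xi_t$ carries $N_0$ to $N_t$. It is defined and holomorphic on a fixed neighbourhood of $N_0$ for $0\leq t\leq 1$.

Each $N_t$ has a basis of compact polynomially convex neighbourhoods. So $[0,1]$ can be divided into finitely many intervals, on each of which $N_t$ stays in the interior of one such compact set, near which $\chi_t$ is holomorphic. By the Oka--Weil theorem, $i\chi_t$ can be approximated uniformly on these sets by polynomials which are piecewise constant in $t$. Taking odd parts, the polynomials may be assumed odd. Their flows approximate $\Psi_1$ uniformly near $N_0$.

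An odd polynomial on $Q$ is a sum of homogeneous harmonic polynomials of odd degree, and those of degree $d$ are spanned by the powers $(\ell\cdot w)^d$ with $\ell$ null. The Hamiltonian flow of a multiple of such a power consists of shears. By the Lie--Trotter formula, $\Psi_1$ is therefore a uniform limit of elements of $\Gamma$ on a neighbourhood of $N_0$. Cauchy's estimates give convergence in $C^\infty$ on $N_0$.
\end{proof}

Polynomial convexity is supplied by the curvature.

\begin{lemma}\label{convex}
The sphere of a Zoll metric with $K\geq0$ is polynomially convex.
\end{lemma}

\begin{proof}
By Theorem \ref{LM}, $G=-\log|\zeta|$ is a continuous non-negative exhaustion of $Q$ which vanishes exactly on $N$. Off $N$ we have $\partial G=-\frac12\kappa$, and so
\[
i\partial\bar\partial G=\tfrac12K\,\dd A
=\frac{K}{4(|\zeta|^{-2}-|\zeta|^2)}\,i\mu\wedge\bar\mu\geq0.
\]
On $N$ the sub-mean value inequality is automatic. Hence $G$ is plurisubharmonic. Plurisubharmonic and holomorphic hulls agree on a Stein manifold, so $N$ is holomorphically convex in $Q$, and therefore polynomially convex in $\C^3$.
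\end{proof}

\subsection{From metrics to spheres}

The last ingredient is that the sphere depends continuously on the metric. The proof uses a weighted form of the Radon transform studied by Guillemin \cite{Gu}.

\begin{lemma}\label{continuity}
If Zoll metrics $g_j$ converge to a Zoll metric $g$, then their spheres can be chosen, within their $\SO(3,\C)$-orbits, to converge to the sphere of $g$.
\end{lemma}

\begin{proof}
The geodesic flows are free circle actions which converge. So the spaces of oriented geodesics can be identified, compatibly with reversal, in such a way that the quotient maps converge. Let $E_g$ be the three-dimensional space of odd functions of a geodesic spanned by the components of $\beta$.

For an odd function $f$, let $Tf$ be the $(-3)$rd Fourier coefficient of its pull-back to $SM$. Then $E_g=\ker T$. Indeed, the geodesic spray shifts Fourier modes by $\pm1$, so if $Tf=0$ then the sum of the modes below $-3$ is itself invariant. Its conjugate has only positive modes, and so it vanishes by the case $n=0$ of Lemma \ref{polynomials}. The case $n=1$ now gives $f\in E_g$.

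Regard odd functions as sections of a line bundle over the space of unoriented geodesics. Up to a positive constant, the Schwartz kernel of $T^*T$ at $(\gamma,\gamma')$ is
\[
\sum_{\gamma\cap\gamma'}\frac{e^{3i\vartheta}}{|\sin\vartheta|},
\]
where $\vartheta$ is the angle of intersection. Distinct geodesics cross transversally, so this is smooth off the diagonal. At a small distance $\epsilon$ from the diagonal, $\gamma'$ is a normal graph over $\gamma$ of height $\epsilon(Y+O(\epsilon))$, where $Y$ is a non-zero Jacobi field. The zeros of $Y$ are simple. So the kernel is $\epsilon^{-1}$ times a function which is smooth in polar coordinates, with leading term $\sum_{Y=0}|Y'|^{-1}$.

This term is positive and even in $Y$. The Fourier transform of an even function on the plane, homogeneous of degree $-1$, is a multiple of the same function turned through a right angle. Hence $T^*T$ is an elliptic pseudodifferential operator of order $-1$.

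This description depends continuously on the metric, so the elliptic estimates hold uniformly for the $g_j$. An $L^2$-bounded sequence $f_j\in E_{g_j}$ therefore has a subsequence converging smoothly to an element of $E_g$. As all these spaces have dimension three, there are invertible linear maps $A_j$ with $A_j\beta_j\to\beta$. The image of $A_j\beta_j$ lies on $\{B_j=1\}$ for a quadratic form $B_j$. No non-zero quadratic form vanishes on $N$, so $B_j(w)\to w\cdot w$. After corrections tending to the identity, the $A_j$ are thus orthogonal. Since the spheres are invariant under $-1$, this proves the lemma.
\end{proof}

\subsection{The approximation theorem}

Let $\mathcal Z$ be the space of Zoll metrics with $K\geq0$.

\begin{theorem}\label{density}
Let $g$ be a Zoll metric which is sufficiently close to the round metric, or which lies in the same connected component of $\mathcal Z$. Then, for every $n$, $g$ is a $C^\infty$ limit of superintegrable metrics which have no non-trivial polynomial integral of degree at most $n$.
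\end{theorem}

\begin{proof}
Let $\mathcal A\subset\mathcal Z$ consist of the metrics whose spheres lie in the closure of $\Gamma\cdot S$. It contains the round metric, and it is closed by Lemma \ref{continuity}. It is also open. Indeed, if $N$ is the sphere of a metric in $\mathcal A$, then Lemmas \ref{convex} and \ref{move} provide a neighbourhood $\mathcal U$ of $N$. This contains a member of $\Gamma\cdot S$, which is real analytic, so all of $\mathcal U$ lies in the closure of $\Gamma\cdot S$. By Lemma \ref{continuity}, $\mathcal U$ contains the sphere of every nearby Zoll metric. Hence $g\in\mathcal A$.

To remove the integrals of low degree, we next find admissible spheres $S^*$, arbitrarily close to $S$, on which no non-constant polynomial is real. Let $A_1,A_2\in\SO(3,\C)$ be rotations through small non-zero imaginary angles about two different real axes. The spheres $A_1S$ and $A_2S$ are the graphs of $\dd f_1$ and $\dd f_2$ for small odd functions on $S$. Cutting off $f_1,f_2$ by even functions with small disjoint supports gives an admissible sphere $S^*$ which contains open pieces of $S$, $A_1S$ and $A_2S$.

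A polynomial $F$ which is real on $S^*$ is, by analytic continuation, real on all three of these spheres. Since $\bar A_i=A_i^{-1}$, this gives $F\circ A_i^2=F$ on $Q$. The powers of $A_i^2$ are Zariski dense in the group of complex rotations about its axis. So $F$ is invariant under rotations about two axes, and is constant.

Now choose $\Phi\in\Gamma$ with $\Phi(S)$ close to the sphere $N$ of $g$. Then choose $S^*$ so close to $S$ that $\Phi(S^*)$ is still close to $N$ and that Lemma \ref{move} applies to it. The sphere $\Phi(S^*)$ is a limit of spheres $N_j\in\Gamma\cdot S$, and no non-constant polynomial is real on it. For large $j$, no non-constant polynomial of degree at most $n$ is real on $N_j$. Otherwise, normalising these polynomials modulo real constants and passing to a subsequence would give one which is real on $\Phi(S^*)$.

By Proposition \ref{deform}, such an $N_j$ is the sphere of a metric close to $g$. This metric is superintegrable by Proposition \ref{superintegrable}, and has no non-trivial integral of degree at most $n$ by Lemma \ref{polynomials}.
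\end{proof}

\section{Formulae for the metrics}\label{formulae}

\subsection{The space of discs}

When the sphere is $\Phi(S)$, the Riemann--Hilbert problem of Proposition \ref{deform} is a finite system of algebraic equations. A solution has the form $w=\Phi(J)$, where $J(\zeta)$ is an odd $\C^3$-valued Laurent polynomial of degree at most $\deg\Phi^{-1}$. The conditions are that $J$ maps the unit circle to $S$ and that $\Phi(J)$ has only a simple pole at $0$. The manifold $P$ is a component of the set of solutions, and $M$ is its quotient by rotations of $\zeta=e^{i\alpha}$. Since $\Phi$ preserves $\Omega$, equations (\ref{kernel}) and (\ref{metric}) give
\begin{equation}\label{explicit}
g(\delta J,\delta J)=\frac1\pi\int_0^{2\pi}\det\Bigl(J,\frac{\partial J}{\partial\alpha},\delta J\Bigr)^2\dd\alpha.
\end{equation}
For $\Phi$ the identity, the loops $J$ are the great circles and (\ref{explicit}) is the round metric.

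\subsection{An example: a single cubic shear}

Write $w_\pm=w_1\pm iw_2$, so that $Q$ is given by $w_+w_-+w_3^2=1$. Take $\ell=(1,i,0)$ and $\phi(t)=i\varepsilon t^3/3$, where $\varepsilon\neq0$ is real and small. The shear (\ref{shear}) is $\Phi(w)=w'$, where
\[
w'_+=w_+,\qquad w'_3=w_3+\varepsilon w_+^3,\qquad
w'_-=w_--2\varepsilon w_+^2w_3-\varepsilon^2w_+^5.
\]
By Proposition \ref{deform}, $\Phi(S)$ is the sphere of a metric $g_\varepsilon$. The condition that $\Phi(J)$ has a simple pole says that, on the unit circle,
\begin{align*}
J_+&=a\zeta^{-1}+b\zeta+(2\varepsilon\bar a^2\bar c+\varepsilon^2\bar a^4\bar b)\zeta^3-\varepsilon^2\bar a^5\zeta^5,\\
J_3&=2\re\bigl(c\zeta^{-1}-\varepsilon a^3\zeta^{-3}\bigr)
\end{align*}
for some $(a,b,c)\in\C^3$. In the remaining condition $|J_+|^2+J_3^2=1$, the modes $\pm6$ and $\pm4$ cancel identically. The modes $-2$ and $0$ give one complex and one real equation. They are perturbations of the equations
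\[
a\bar b+c^2=0,\qquad |a|^2+|b|^2+2|c|^2=1
\]
for the unit circle bundle of the round sphere, and $P$ is the set of nearby solutions. The metric is (\ref{explicit}). Evaluation at $\zeta=1$ gives a cubic integral $J_3$ and quintic integrals $J_1,J_2$.

It remains to check for integrals of degree one or two. Give $w_+,w_3,w_-$ the weights $1,0,-1$. The set of weights occurring in a polynomial which is real on $S$ is symmetric about zero. Modulo constants, the polynomials of degree at most two on $Q$ have the basis
\[
w_+,\quad w_+^2,\quad w_3,\quad w_+w_3,\quad w_-,\quad w_3^2,\quad w_3w_-,\quad w_-^2.
\]
After composition with $\Phi$, none of these contains a weight below $-2$, and their highest weights are $1,2,3,4,5,6,8,10$ respectively. So a combination which is real on $\Phi(S)$ involves only the first two. It then has no negative weights, and so is constant. With Lemma \ref{polynomials} this gives the final result.

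\begin{theorem}
For small real $\varepsilon\neq0$, the metric $g_\varepsilon$ on $S^2$ is superintegrable, with integrals of degrees three and five. It has no non-trivial integral of degree one or two.
\end{theorem}

\end{document}
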